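\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\bh}{\widehat\beta}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\KL}{\mathrm{KL}}
\title{Exact statistical limits of high-dimensional regression\\ for arbitrary errors, priors and sample sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, with sharp constants, how well a regression vector $\beta$ can be estimated from $n$ observations with random design. The information that the data carry about $\beta$ is
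$$
\inf_{s>0}\ \{R_\beta(s)+nH(s)\}\;,
$$
and the minimizer gives the smallest achievable squared error. Here $H$ depends only on the errors and $R_\beta$ only on the prior. Formulas of this kind were known for special priors in special asymptotic regimes. Ours is non-asymptotic and holds for every prior, up to a small relative error and a polylogarithmic remainder. It covers linear models whose predictors have independent, possibly non-Gaussian, entries, and generalized linear models with Gaussian predictors.

For robust regression we obtain the exact minimax error for essentially arbitrary error densities, regular or not, whenever $(\log n)^C\leq p\leq(1-\delta)n$. It is the minimizer of $n\,h(\eps+\sqrt sZ)-\frac p2\log s$, where $h$ is the differential entropy and $Z$ is standard normal. We also prove the all-or-nothing transition for $k$-sparse signals in the whole range $k=o(p)$.
\end{abstract}

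\section{Introduction}
Consider the linear model $Y_i=X_i^\top\beta+\eps_i$, $1\le i\le n$, with $\beta\in\R^p$. For fixed $p$ and a smooth error density, maximum likelihood is efficient and its error is governed by the Fisher information $I(\eps)$. When $p/n\to\kappa\in(0,1)$ this fails. The error of a convex $M$-estimator is then described by a system of two equations, found in \cite{EBBLY} and proved by El Karoui \cite{EK} and by Donoho and Montanari \cite{DM}. Bean, Bickel, El Karoui and Yu \cite{BBEY} optimized this system over the loss function. For log-concave errors, the best squared error $s$ solves
\begin{equation}\label{eq:BBEY}
s\,I(\eps+\sqrt sZ)=p/n\;,\qquad Z\sim\cN(0,1)\;.
\end{equation}
See also \cite{AG}. Behind this work lies a more general question. What is the smallest error that \emph{any} estimator can reach, given the error distribution, the sample size and whatever is known about $\beta$?

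There are two kinds of partial answers. Entropy methods \cite{LeCam,YB} apply very widely, but they determine rates and not constants. For non-regular errors even the rates are recent: Compton and Schramm \cite{CS} obtained them, up to logarithmic factors, for mixtures of symmetric log-concave densities. In fixed dimension, each type of singularity of the density has its own limit theory \cite{IH}.

The replica method of statistical physics \cite{Tanaka,GV} predicts exact constants for Bayes estimators. The prediction was proved for Gaussian errors in \cite{RP,BDMK}, and for generalized linear models by Barbier, Krzakala, Macris, Miolane and Zdeborov\'a \cite{BKMMZ}, which is the closest earlier work. These theorems require $n$ proportional to $p$, a fixed noise model and a prior with i.i.d.\ coordinates. Extensions have treated particular models, such as multi-layer priors \cite{CX} and some ranges of sparsity \cite{RXZ,LMB}.

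We show that the replica formula needs no asymptotic regime and no structure in the prior. It holds as soon as the information in the data exceeds a power of a logarithm.

Our proof trades observations for Gaussian side information along an adaptively chosen path. This idea comes from adaptive interpolation \cite{BM,BKMMZ} and from the Hamilton--Jacobi approach \cite{Mourrat,CX}. Those methods rely on concentration of the overlap, which is false for a general prior. We replace the overlap by the accuracy to which $\beta$ can be placed in a short list, and we prove inequalities that hold for each realization. The lower bound for one observation combines a conditional central limit argument in the spirit of \cite{DF,RP} with a density increment argument like the one used for spread families in \cite{ALWZ}. The path is a variant of the rotor walk \cite{HP}.

\subsection{Focus of the paper}
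Let $\beta$ have an arbitrary law $\pi$ on $\R^p$. The predictors $X_i$ are i.i.d.\ and independent of $\beta$. Given these, the responses $Y_i$ are independent, with densities $P(\cdot\mid X_i^\top\beta)$ with respect to a probability measure $Q$. We treat two cases. Below, $G$ and $Z$ are independent $\cN(0,1)$ variables and $I(\cdot\,;\cdot)$ is mutual information.
\begin{itemize}
\item \textbf{Case L} (linear models). Here $\norm\beta\le1$ and $Y_i=X_i^\top\beta+\eps_i$, recorded modulo some positive number, with $Q$ uniform. The entries of $X_i$ are independent, with mean $0$, variance $1$ and densities $g_j$ such that $\int e^{|x|}|dg_j(x)|\le K_0$. We set
$$
H(s)=I(Z;\sqrt sZ+\eps)\;,\qquad d(\beta,\bh)=\norm{\bh-\beta}^2\;.
$$
\item \textbf{Case G} (generalized linear models). Here $\norm\beta=1$, $X_i\sim\cN(0,\mathrm{Id}_p)$, and $P$ is arbitrary. Estimators are unit vectors. With $Y\sim P(\cdot\mid\sqrt{1-s}\,G+\sqrt sZ)$, we set
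$$
H(s)=I(Z;Y\mid G)\;,\qquad d(\beta,\bh)=1-(\bh^\top\beta)^2\;,
$$
and $H(s)=H(1)$ for $s>1$.
\end{itemize}
A number $\Lambda\ge2$ bounds the numerical precision of the problem:
\begin{itemize}
\item \textbf{R1}: $n\le e^\Lambda$ and $e^{-\Lambda}\le P\le e^\Lambda$. In Case L, also $p\le e^\Lambda$.
\item \textbf{R2}: $nH(e^{-\Lambda})\le\Lambda$, and $n\,\E\,\KL\big(P(\cdot\mid X^\top a)\,\|\,P(\cdot\mid X^\top a')\big)\le\Lambda$ whenever $\norm{a-a'}^2\le2e^{-\Lambda}$. In Case G this is required only for unit vectors $a,a'$.
\end{itemize}
The prior enters through the Gaussian sequence model. Put
$$
K_\beta(t)=\KL\Big(\cN(\sqrt t\beta,\mathrm{Id}_p)\,\Big\|\int\cN(\sqrt t\beta',\mathrm{Id}_p)\,\pi(d\beta')\Big)\;,\qquad R_\beta(s)=\sup_{t\ge0}\Big\{K_\beta(t)-\frac{ts}2\Big\}\;,
$$
and
\begin{equation}\label{eq:formula}
\boxed{\ \cI_\beta(n)=\inf_{s>0}\,\{R_\beta(s)+nH(s)\}\;.\ }
\end{equation}
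Let $\iota_n$ be the logarithm of the density of the posterior with respect to $\pi$, evaluated at the true $\beta$. Its mean is the mutual information between $\beta$ and the data. In the next two theorems $C$ depends only on $K_0$, and
$$
\mathcal E_\delta=\delta\,\cI_\beta(n)+(\Lambda/\delta)^C\;.
$$

\begin{theorem}\label{thm:info}
Assume \textbf{R1}--\textbf{R2}, in Case L or Case G. For every prior $\pi$ and every $\delta\in(0,1)$, with probability at least $1-\delta$,
$$
|\iota_n-\cI_\beta(n)|\le\mathcal E_\delta\;.
$$
\end{theorem}

\begin{theorem}\label{thm:error}
Under the same assumptions, let $1\le b\le n/2$ be an integer.
\begin{enumerate}
\item[(a)] Every estimator satisfies, with probability at least $1-\delta$,
$$
b\,H(d(\beta,\bh))\ge\cI_\beta(n+b)-\cI_\beta(n)-\mathcal E_\delta\;.
$$
\item[(b)] Some estimator satisfies, with probability at least $1-\delta$,
$$
b\,H(d(\beta,\bh))\le\cI_\beta(n-b)-\cI_\beta(n-2b)+\mathcal E_\delta\;.
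$$
\end{enumerate}
\end{theorem}

If $s(m)$ attains the infimum defining $\cI_\beta(m)$, then
\begin{equation}\label{eq:slopes}
bH(s(m+b))\le\cI_\beta(m+b)-\cI_\beta(m)\le bH(s(m))\;.
\end{equation}
So Theorem \ref{thm:error} places the optimal error between $s(n+b)$ and $s(n-2b)$, up to $\mathcal E_\delta/b$ on the scale of $H$. Some slack in $n$ is unavoidable, because the minimizer can jump.

We now state the consequence for robust regression. It concerns the ordinary linear model, with real responses.

\begin{theorem}\label{thm:minimax}
Let the predictors be as in Case L, and let the errors be i.i.d.\ with a known density $f$, which may depend on $n$. Suppose that
$$
f(x)\le\frac{e^L}{1+x^2}\;,\qquad\int|f(x+z)-f(x)|\,dx\le n^{-2}\ \text{ for }|z|\le e^{-L}\;,
$$
where $\log n\le L\le p^c$ and $c>0$ depends only on $K_0$. For $m>p$, let
$$
s_f(m)\in\operatorname*{argmin}_{s>0}\Big\{m\,h(\eps+\sqrt sZ)-\frac p2\log s\Big\}\;.
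$$
Fix $\delta\in(0,1/2)$ and let $p\to\infty$ with $(1-\delta)n\ge(1+\delta)p$.
\begin{enumerate}
\item[(a)] If $\beta$ is uniform on the ball of radius $e^{L^2}$, every estimator satisfies
$$
\Prob\big(\norm{\bh-\beta}^2\ge(1-\delta)\,s_f((1+\delta)n)\big)\to1\;.
$$
\item[(b)] Some estimator satisfies, uniformly over $\beta$ in that ball,
$$
\Prob\big(\norm{\bh-\beta}^2\le(1+\delta)\,s_f((1-\delta)n)\big)\to1\;.
$$
\end{enumerate}
\end{theorem}

By de Bruijn's identity, $s_f(n)$ solves \eqref{eq:BBEY}. The equation derived for convex $M$-estimators thus governs all estimators, without symmetry, unimodality or moments of the errors. When it has several roots, the entropy selects the right one.

The theorem also covers regular and non-regular problems at once. Suppose that $f$ is fixed, $p/n\to0$, and $h(\eps+\sqrt sZ)-h(\eps)\sim c_0s^\gamma$ as $s\to0$. Then
$$
s_f(n)\sim\Big(\frac p{2\gamma c_0n}\Big)^{1/\gamma}\;.
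$$
Finite Fisher information gives $\gamma=1$ and $c_0=I(\eps)/2$, which is the Cram\'er--Rao bound. Errors uniform on $[-1,1]$ give $\gamma=1/2$ and $c_0=-\int_\R\Phi\log\Phi\approx0.903$, where $\Phi$ is the normal distribution function. In that case the optimal $\norm{\bh-\beta}$ is asymptotic to $p/(c_0n)$.

\subsubsection*{Remarks on the assumptions}
One should think of $\Lambda$ and $L$ as powers of $\log n$. A fixed density of bounded variation with $f(x)=O(x^{-2})$ satisfies the conditions of Theorem \ref{thm:minimax} with $L=O(\log n)$.

The reduction modulo a number in Case L and the lower bound on $P$ are only conveniences. Taking a very large modulus, and replacing each response by a draw from $Q$ with very small probability, has a negligible effect on the experiment and on $H$. Section \ref{sec:robust} gives the details.

In Case G the dimension plays no role. A covariance $\Sigma$ can be absorbed in the prior by working with $\Sigma^{1/2}\beta$.

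The dependence of \eqref{eq:formula} on $\beta$ is needed, since $\pi$ may be a mixture of priors of very different complexity. If $\pi$ is invariant under a group of isometries acting transitively on its support, then $K_\beta(t)$ is simply the mutual information in the sequence model.

\subsubsection*{Notations}
Constants $C,c>0$ depend only on $K_0$ and may change from line to line. We fix $\eta>0$ smaller than such a constant, and set
$$
\lambda=\frac\eta{3\Lambda}\;,\qquad\rho=\rho(\eta)=\frac{c\eta}{\Lambda^2}\;,\qquad A=(\Lambda/\eta)^3\;.
$$
The letter $\Gamma$ stands for any deterministic quantity bounded by $(\Lambda/\eta)^C$. An event is \emph{rare} if its probability is at most $\Gamma e^{-A}$. A \emph{$\sigma$-ball} is a set $\{\beta:\norm{\beta-a}^2<\sigma\}$.

\section{Preliminaries}
\subsection{General remarks}
\begin{lemma}\label{lem:concave}
$H$ is nondecreasing and concave, with $H(0)=0$ and $H\le2\Lambda$.
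\end{lemma}
\begin{proof}
Let $B$ be a real Brownian motion on $[0,T]$, with $T=1$ in Case G and $T$ arbitrary in Case L. Let $Y\sim P(\cdot\mid B_T)$ and $F_r(y,z)=\E P(y\mid z+B_T-B_r)$. Then $H(s)=I(B_T;Y)-I(B_{T-s};Y)$. By It\^o's formula, for $r<T$,
$$
\frac d{dr}I(B_r;Y)=\frac12\int\E\,\frac{(\partial_zF_r(y,B_r))^2}{F_r(y,B_r)}\,Q(dy)\;.
$$
Both $F_r(y,B_r)$ and $\partial_zF_r(y,B_r)$ are martingales, and $(a,b)\mapsto a^2/b$ is convex. So this derivative is nonnegative and nondecreasing. The bound on $H$ follows from \textbf{R1}.
\end{proof}
We write $H'$ for the right derivative. We will often use $sH'(s)\le H(s)$, and $H(\alpha s)\le\alpha H(s)$ for $\alpha\ge1$. Note also that $\cI_\beta$ is nonnegative, nondecreasing and concave.

\begin{lemma}\label{lem:dev}
If $|\xi|\le2\Lambda$ and $\E e^{-\xi}=1$, then
$$
\E e^{\lambda\xi}\le e^{\lambda(1+\eta)\E\xi}\quad\text{and}\quad\E e^{-\lambda\xi}\le e^{-\lambda(1-\eta)\E\xi}\;.
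$$
\end{lemma}
\begin{proof}
For $x\le2\Lambda$ we have $x^2\le(2+2\Lambda)(e^{-x}-1+x)$. Hence $\E\xi^2\le3\Lambda\E\xi$. Now use $e^w\le1+w+w^2$ for $|w|\le1$.
\end{proof}

\subsection{Gaussian side information}
Let $W_t=t\beta+B_t$, where $B$ is now a Brownian motion in $\R^p$ independent of everything else. Let $\cD_{m,t}$ consist of the first $m$ observations and $(W_r)_{r\le t}$. Put
$$
u(m,t)=\log\frac{d\pi(\cdot\mid\cD_{m,t})}{d\pi}(\beta)\;,
$$
so that $\iota_n=u(n,0)$. By Bayes' rule, an increment of $u$ is the log-ratio of the density of the new data given $\beta$ to their predictive density. Markov's inequality gives, for $m'\ge m$ and $t'\ge t$,
\begin{equation}\label{eq:mono}
\Prob\big(u(m',t')\le u(m,t)-x\mid\beta\big)\le e^{-x}\;.
\end{equation}
For fixed $m$, let $\bar\beta_t=\E(\beta\mid\cD_{m,t})$. It\^o's formula gives
\begin{equation}\label{eq:ito}
du(m,t)=\tfrac12\norm{\beta-\bar\beta_t}^2dt+(\beta-\bar\beta_t)^\top dB_t\;.
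\end{equation}
Since $K_\beta(t)=\E(u(0,t)\mid\beta)$, we have $0\le K_\beta'\le2$, so $R_\beta(s)=0$ for $s\ge4$. By Jensen's inequality, $K_\beta(t)\le t\sigma/2-\log\pi(\norm{\cdot-\beta}^2<\sigma)$. So $R_\beta$ is finite on $(0,\infty)$ for $\beta$ in the support of $\pi$.

\begin{lemma}\label{lem:K}
Let $t_2\ge(1+\eta)t_1$ and $\theta\in(0,1)$. Given $\beta$, each of the inequalities
$$
u(0,t_2)\ge K_\beta(t_1)-\frac C{\eta\theta}\;,\qquad u(0,t_1)\le K_\beta(t_2)+\frac C{\eta\theta}
$$
holds with probability at least $1-\theta$.
\end{lemma}
\begin{proof}
By \eqref{eq:mono} we may assume $t_1>0$. As a function of $B_r$, $u(0,r)$ has gradient $\beta-\bar\beta_r$. The Gaussian Poincar\'e inequality gives $\mathrm{var}(u(0,r)\mid\beta)\le2rK_\beta'(r)$.

Let $x=8/(\eta\theta)$ and $g=K_\beta-K_\beta(t_1)+x$. Since $\int_{t_1}^{t_2}g'/g^2\le1/x$, some $r\in[t_1,t_2]$ has $rK_\beta'(r)\le2g(r)^2/(\eta x)$. By Chebyshev's inequality, $u(0,r)\ge K_\beta(r)-g(r)=K_\beta(t_1)-x$ with probability at least $1-\theta/2$. Now apply \eqref{eq:mono}. For the second inequality use $g=K_\beta(t_2)-K_\beta+x$.
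\end{proof}

\section{The information carried by one observation}
The function $H$ may be as small as $1/n$, so we need estimates with small \emph{relative} error. For $a\in\R^p$ and $s\ge0$, put
$$
P_{a,s}(y\mid x)=\E_ZP(y\mid x^\top a+\sqrt sZ)\;,\qquad D_\beta(a,s)=\E\,\KL\big(P(\cdot\mid X^\top\beta)\,\|\,P_{a,s}(\cdot\mid X)\big)\;.
$$
In Case G we only use pairs with $s\le1$ and $a=\sqrt{1-s}\,e$, where $e$ is a unit vector, called the \emph{axis}. In Case L the axes are the coordinate vectors. For $s>0$, we say that $\beta$ \emph{fits} $(a,s)$ if $v=(\beta-a)/\sqrt s$ satisfies $|\norm v^2-1|\le\rho$, and $|v^\top e|\le\rho$ for every axis $e$. In Case L we also write $J(w)=I(X;X^\top w+\eps)$, for vectors $w$ of any dimension.

\subsection{Comparison with $H$}
\begin{lemma}\label{lem:compare}
Suppose that $\beta$ fits $(a,s)$, and let $Y\sim P(\cdot\mid X^\top\beta)$.
\begin{enumerate}
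\item[(i)] $|D_\beta(a,s)-H(s)|\le\eta H(s)+e^{-\Lambda}$.
\item[(ii)] If $\beta'=a+\sqrt s\,v'$ also fits and $|v^\top v'|\le\rho$, then
$$
\E\,\frac{P(Y\mid X^\top\beta')}{P_{a,s}(Y\mid X)}\le1+2\eta H(s)+e^{-\Lambda}\;.
$$
\end{enumerate}
Furthermore, in Case L, if $\norm w_\infty\le\rho\norm w$, then
\begin{equation}\label{eq:J}
J(w)\ge(1-3\eta)H(\norm w^2)-2e^{-\Lambda}\;.
\end{equation}
\end{lemma}
\begin{proof}
Let $V=X^\top v$ and $V'=X^\top v'$. For (i), let $V'$ be an independent copy of $V$; this amounts to doubling the dimension. In Case G let $G=X^\top e$ and $r=\sqrt{1-s}$. In Case L let $G$ be an independent normal variable, let $r=0$, and replace $Y$ by $Y-X^\top a$. In both cases $Y\sim P(\cdot\mid rG+\sqrt sV)$.

Let $\nu$ be the law of $(G,V,V')$ and let $\gamma$ be the standard normal law on $\R^3$. For $T=C\sqrt\Lambda$, we have $|d\nu/d\gamma-1|\le\eta$ on $[-T,T]^3$, and both laws give mass at most $e^{-6\Lambda}$ to the complement. In Case G this holds because $\nu$ is normal with covariance $\mathrm{Id}+O(\rho)$. In Case L it is Lemma \ref{lem:llt}.

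Put $F(y\mid g)=\E_ZP(y\mid rg+\sqrt sZ)$ and $\ell_{g,y}(z)=P(y\mid rg+\sqrt sz)/F(y\mid g)$. The function $\KL(P(\cdot\mid rg+\sqrt sz)\|F(\cdot\mid g))$ takes values in $[0,2\Lambda]$. Its $\nu$-integral is $D_\beta(a,s)$ and its $\gamma$-integral is $H(s)$. This proves (i).

The expectation in (ii) equals $1+\int\chi\,d\nu$, where
$$
\chi(g,z,z')=\int(\ell_{g,y}(z)-1)(\ell_{g,y}(z')-1)F(y\mid g)\,Q(dy)\;.
$$
We have $|\chi|\le e^{2\Lambda}$ and $\int\chi\,d\gamma=0$. Under $\gamma$, $\ell_{g,y}$ is the density of $V$ given $(G,Y)=(g,y)$, relative to $\cN(0,1)$. Pinsker's inequality therefore gives
$$
\int|\chi|\,d\gamma\le\E_\gamma\norm{\ell_{G,Y}-1}_{L_1(\cN(0,1))}^2\le2H(s)\;.
$$
This proves (ii).

Finally, take $s=\norm w^2$, $v=w/\norm w$, and $V'$ an independent copy of $V$. Then $J(w)=\E\log\ell_{G,Y}(V)-\E\log\E_{V'}\ell_{G,Y}(V')$. The two bounds just proved and $\log x\le x-1$ give \eqref{eq:J}.
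\end{proof}

\subsection{When $\beta$ is close to a known point}
\begin{lemma}\label{lem:cover}
For every $a_0\in[-1,1]^p$ there is a set $\cC(a_0)$ of at most $e^\Gamma$ pairs with the following property. For every $\beta$, some $(a,s)\in\cC(a_0)$ and some $\tau\le\norm{\beta-a_0}^2$ satisfy
$$
D_\beta(a,s)\le(1+C\eta)H(\tau)+\Lambda/n\;.
$$
In Case L, all the vectors $a$ lie in $[-1,1]^p$. Moreover $\tau=\norm{w_{S^c}}^2$ for $w=\beta-a_0$ and a set $S$ of coordinates, and either $\tau\le e^{-\Lambda}$ or $\norm{w_{S^c}}_\infty\le\rho\norm{w_{S^c}}/2$.
\end{lemma}
\begin{proof}
We use grids of mesh $e^{-A}$.

In Case G, let $e=\pm a_0/\norm{a_0}$, with the sign chosen so that $e^\top\beta\ge0$. (If $a_0=0$, use any fixed direction.) Let $\tau=1-(e^\top\beta)^2$. If $\tau\le e^{-\Lambda}$, use the pair $(e,0)$ and \textbf{R2}. Otherwise round $\tau$ up to a grid point $s\le1$. Then $\beta$ fits $(\sqrt{1-s}\,e,s)$, and Lemma \ref{lem:compare}(i) applies.

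In Case L, put the largest coordinates of $w$ into $S$, one at a time, until one of the two stated conditions holds. Each step multiplies $\norm{w_{S^c}}^2$ by at most $1-\rho^2/4$. Since $\norm w^2\le4p$, we get $|S|\le C\Lambda/\rho^2$. Let $a$ agree with $a_0$ off $S$, and with $\beta$, rounded to the grid, on $S$. If $\tau\le e^{-\Lambda}$, use $(a,0)$ and \textbf{R2}. Otherwise $\beta$ fits $(a,s)$, where $s$ is $\tau$ rounded to the grid. Since $p\le e^\Lambda$, at most $e^\Gamma$ pairs can arise.
\end{proof}

\subsection{When the law of $\beta$ is spread out}
\begin{lemma}\label{lem:spread}
Let $q_0=C\Lambda^2/\rho^2$ and $\sigma\in[e^{-\Lambda},1]$. Suppose that $\beta\sim\mu$, where $\mu$ gives mass at most $e^{-q_0}$ to every $\sigma$-ball. Then
$$
I(\beta;Y\mid X)\ge(1-C\eta)H(\sigma)-Ce^{-\Lambda}\;.
$$
\end{lemma}
\begin{proof}
Let $\rho_1=c\rho$, and let $U$ be a set with $\mu(U)\ge\eta$. It lies in a ball with center $a=0$ and squared radius $s=2$. If some $(1-\rho_1^2)s$-ball carries at least a fraction $e^{-10\Lambda}$ of the mass of $U$, intersect $U$ with that ball, update $(a,s)$, and repeat.

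We would reach $s\le\sigma$ within $C\Lambda/\rho^2$ steps, with $\mu(U)>e^{-q_0}$ still true. The hypothesis rules this out, so the procedure stops with $s>\sigma$. Let $\mu_U$ be $\mu$ conditioned on the final set.

For a unit vector $e$, the points of $U$ with $e^\top(\beta-a)\ge\rho_1\sqrt s$ lie in the $(1-\rho_1^2)s$-ball centered at $a+\rho_1\sqrt s\,e$. So they have $\mu_U$-mass less than $e^{-10\Lambda}$. The same holds for the points with $\norm{\beta-a}^2<(1-\rho_1^2)s$. Draw $\beta,\beta'$ independently from $\mu_U$. We apply these facts to the axes and to the direction of $\beta'-a$, with both signs. Outside an event of probability $Ce^{-9\Lambda}$, the pair then satisfies the hypotheses of Lemma \ref{lem:compare}(ii).

In Case G we must also put $(a,s)$ in the required form. The stopping rule forces $(1-\rho_1^2)s\le1$, so we may replace $s$ by $s\wedge1$. Let $e$ be the direction of $a$, arbitrary if $a=0$. Outside the event above, $1-(e^\top\beta)^2=s(1+O(\rho_1^2))$ and $e^\top\beta\ge-2\rho_1\sqrt s$. Hence $|e^\top\beta-\sqrt{1-s}|\le C\rho_1\sqrt s$. Replacing $a$ by $\sqrt{1-s}\,e$ therefore preserves the hypotheses.

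Under $\mu_U$, the inequality $\log x\le x-1$ now gives
\begin{align*}
I(\beta;Y\mid X)&=\E D_\beta(a,s)-\E\log\E_{\beta'}\frac{P(Y\mid X^\top\beta')}{P_{a,s}(Y\mid X)}\\
&\ge(1-3\eta)H(s)-Ce^{-\Lambda}\;,
\end{align*}
where the exceptional pairs contribute at most $Ce^{2\Lambda}e^{-9\Lambda}$.

We extract such sets one after another, until the remaining mass is less than $\eta$. Conditioning on the set that contains $\beta$ can only decrease $I(\beta;Y\mid X)$. Since $H(s)\ge H(\sigma)$ for each set, the lemma follows.
\end{proof}

\section{Adding or leaving out a block of observations}
\subsection{Lists}
Let $\cS$ be the set of numbers $e^{-\Lambda}(1+\eta)^j\le5$, $j\ge0$. Its size is $M\le C\Lambda/\eta$. Let $q=q_0+A+2\Lambda$.

Given $\cD_{m,t}$ and $\sigma\in\cS$, we build a list of $\sigma$-balls. As long as some $\sigma$-ball contains more than $e^{-q}$ of posterior mass not yet covered, we add it. For $\sigma>1$ we take the single ball centered at $0$. Centers can be taken from a countable dense subset of the unit ball, which makes all choices measurable.

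The list has at most $e^q$ members. We call $\beta$ \emph{$\sigma$-listed} if it lies in one of them. For any $\sigma$-ball $\mathcal B$ determined by $\cD_{m,t}$,
\begin{equation}\label{eq:list}
\Prob(\beta\in\mathcal B\text{ and }\beta\text{ is not }\sigma\text{-listed})\le e^{-q}\;.
\end{equation}
Let $\sigma(m,t)$ be the smallest $\sigma\in\cS$ for which $\beta$ is $\sigma$-listed. We write $\sigma^\circ=\sigma\mathbf 1\{\sigma>e^{-\Lambda}\}$.

\subsection{The four increments of $u$}
The random number $\sigma(m,t)$ controls the increments of $u$ in all four directions.

\begin{proposition}\label{prop:four}
There is $\zeta=C\eta$ such that the following holds. Fix integers $m,b\le2n$ and $t\ge0$, and let $\sigma=\sigma(m,t)$. Each of these statements fails only on a rare event:
\begin{align}
u(m+b,t)-u(m,t)&\le(1+\zeta)bH(\sigma)+\Gamma\;,\label{eq:right}\\
u(m,t)-u(m-b,t)&\ge(1-\zeta)bH(\sigma)-\Gamma&&\text{if }b\le m\;,\label{eq:left}\\
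u(m,t')-u(m,t)&\le(1+\zeta)(t'-t)\sigma/2+\Gamma&&\text{for all }t'\ge t\;,\label{eq:up}\\
u(m,t)-u(m,t')&\ge(1-\zeta)(t-t')\sigma^\circ/2-\Gamma&&\text{for a given }t'\le t\;.\label{eq:down}
\end{align}
In \eqref{eq:right} and \eqref{eq:left}, $\sigma$ may be replaced by $\sigma^\circ$.
\end{proposition}
\begin{proof}
The last sentence follows from \textbf{R2}. For each fixed $\sigma\in\cS$, we prove the upper bounds on the event that $\beta$ is $\sigma$-listed, and the lower bounds on the event that it is not. This suffices. Indeed, if $\sigma(m,t)>e^{-\Lambda}$, then $\beta$ is not listed at the scale $\sigma(m,t)/(1+\eta)$. If $\sigma(m,t)=e^{-\Lambda}$, the lower bounds follow from \eqref{eq:mono}.

\medskip\noindent\textbf{a) Proof of \eqref{eq:right}.}
Let $\cC$ be the union of the sets $\cC(a_0)$ over the centers in the list. The average over $\cC$ of $\prod_iP_{a,s}(Y_i\mid X_i)$ is a conditional density for the $b$ new responses. By Markov's inequality, it rarely exceeds $e^A$ times their predictive density. So, for all $(a,s)\in\cC$,
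$$
u(m+b,t)-u(m,t)\le A+\log|\cC|+\sum_{i=m+1}^{m+b}\log\frac{P(Y_i\mid X_i^\top\beta)}{P_{a,s}(Y_i\mid X_i)}\;.
$$
Given $\beta$ and $\cD_{m,t}$, choose the pair provided by Lemma \ref{lem:cover}. The summands are then i.i.d.\ with mean $D_\beta(a,s)$. By Lemma \ref{lem:dev}, their sum rarely exceeds $(1+\eta)bD_\beta(a,s)+A/\lambda$.

\medskip\noindent\textbf{b) Proof of \eqref{eq:left}.}
Condition on $\cD_{m-b,t}$, and number the observations in the block from $1$ to $b$. Let $\bar P_i$ be the predictive density of $Y_i$ given the past and $X_i$. Put $\xi_i(\beta)=\log(P(Y_i\mid X_i^\top\beta)/\bar P_i(Y_i))$. The increment to be bounded is $\sum_i\xi_i(\beta)$.

We define finite measures $\nu_i$, starting from the posterior $\nu_0$ given $\cD_{m-b,t}$. Step $i$ has two parts.
\begin{itemize}
\item While some $\sigma$-ball carries more than a fraction $e^{-q_0}$ of the current mass, delete it. Make at most $\lceil e^{q_0}\rceil$ deletions.
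\item Then reveal $(X_i,Y_i)$ and multiply the measure by $e^{(1-\lambda)\xi_i}$.
\end{itemize}
Let $U$ be the complement of all the deleted balls. By Bayes' rule,
$$
\E\,\nu_b(\R^p)=\E\Big[\mathbf 1\{\beta\in U\}\,e^{-\lambda\sum_i\xi_i(\beta)}\Big]\;.
$$
Let $\mu$ be the normalized measure after the deletions of step $i$. Given the past, the second part of the step multiplies the mass, on average, by $\E e^{-\lambda\xi_i(\beta')}$, where now $\beta'\sim\mu$ and $Y_i\sim P(\cdot\mid X_i^\top\beta')$. Under this law, Gibbs' inequality gives $\E\xi_i(\beta')\ge I(\beta';Y_i\mid X_i)$. By Lemma \ref{lem:dev}, the factor is at most $1$.

If the deletions stopped because no heavy ball was left, Lemmas \ref{lem:dev} and \ref{lem:spread} bound the factor by $e^{-\lambda h_0}$, where $h_0=(1-C\eta)H(\sigma)-Ce^{-\Lambda}$. Otherwise the deletions have already multiplied the mass by at most $e^{-1}\le e^{-\lambda h_0}$. Thus $\E\nu_b(\R^p)\le e^{-\lambda bh_0}$. It is therefore rare that $\beta\in U$ and $\sum_i\xi_i(\beta)\le bh_0-A/\lambda$.

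Finally, at most $b\lceil e^{q_0}\rceil$ balls are deleted, and they are determined by $\cD_{m,t}$. By \eqref{eq:list}, it is rare that $\beta\notin U$ while $\beta$ is not $\sigma$-listed.

\medskip\noindent\textbf{c) Proof of \eqref{eq:up}.}
Average the laws of Brownian motion with drift $a$ over the centers $a$ in the list. The density of this average with respect to the predictive law of $(W_{t'}-W_t)_{t'\ge t}$ is a nonnegative martingale of mean one. So it rarely ever exceeds $e^A$. If $\norm{\beta-a}^2<\sigma$, this gives
$$
u(m,t')-u(m,t)\le A+q+\tfrac12(t'-t)\sigma+(\beta-a)^\top(B_{t'}-B_t)\;.
$$
By the exponential martingale inequality, the last term rarely exceeds $\eta(t'-t)\sigma/2+A/\eta$ for any $t'$.

\medskip\noindent\textbf{d) Proof of \eqref{eq:down}.}
Apply \eqref{eq:list} to the ball centered at $\bar\beta_r$, for each $r\in[t',t]$. By Fubini's theorem and Markov's inequality, it is rare that $\beta$ is not $\sigma$-listed and $\int_{t'}^t\norm{\beta-\bar\beta_r}^2dr<(1-\eta)(t-t')\sigma$. The stochastic integral in \eqref{eq:ito} is rarely below $-\frac\eta2\int_{t'}^t\norm{\beta-\bar\beta_r}^2dr-A/\eta$. The claim follows.
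\end{proof}

\section{Putting things together}
We join the axis $t=0$ to the axis $m=0$ by a path made of horizontal and vertical moves. We know nothing about the regularity of $\sigma(m,t)$ along the path. We therefore keep a separate counter for each value of $\sigma$, and alternate the two moves at successive occurrences of that value. All but $M$ moves can then be grouped in pairs that share the same $\sigma$.

Let $N=\lceil M/\eta\rceil$. If $n<N/\eta$, then $|\iota_n|$ and $\cI_\beta(n)$ are at most $2\Lambda n\le\Gamma$, and Theorem \ref{thm:info} is trivial. We assume $n\ge N/\eta$ in its proof.

The paths below stay in a deterministic set of at most $(N+1)^{M+3}$ points, all with $t\le e^{5\Lambda}$. We apply Proposition \ref{prop:four} and \eqref{eq:mono}, with $x=A$, at all these points, and we also apply \eqref{eq:down} to all integers $t'\le t$. By the choice of $A$, all these inequalities hold together with probability at least $1-\eta$. We work on that event, so the paths may depend on $\beta$ and on all the data. Lemma \ref{lem:K} will be used with $\theta=\eta/M$.

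\subsection{The lower bound in Theorem \ref{thm:info}}
Let $b=\lfloor n/N\rfloor$, $b'=b(1-\zeta)/(1+\zeta)$ and $\Delta_\sigma=2b'H'(\sigma)$. Start at $(Nb,0)$. At a point $(m,t)$ with $m>0$, look at $\sigma=\sigma(m,t)$. If this value is met for the first, third, fifth, \dots\ time, move to $(m-b,t)$. Otherwise move to $(m,t+\Delta_\sigma)$. The path ends at some point $(0,t)$ after at most $2N$ moves.

Pair each vertical move with the previous move having the same $\sigma$. There are at least $N-M$ pairs. By \eqref{eq:left} and \eqref{eq:up}, up to an error $\Gamma$, a pair decreases $u$ by at least
$$
(1+\zeta)b'\,[H(\sigma)-\sigma H'(\sigma)]\ \ge\ b'H(s)-\Delta_\sigma s/2\qquad\text{for every }s\ge0\;.
$$
Here we used the concavity of $H$. An unpaired move increases $u$ by at most $\Gamma$. Summing over the path, and using \eqref{eq:mono} to pass from $Nb$ to $n$, we get
\begin{equation}\label{eq:lowerpath}
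\iota_n\ge u(0,t)-ts/2+(1-C\eta)nH(s)-\Gamma\qquad\text{for every }s\ge0\;.
\end{equation}
Now let $\sigma=\sigma(0,t)$ and $s=(1-\zeta)\sigma^\circ$. By \eqref{eq:up} and \eqref{eq:down}, for every integer $t'\ge0$,
$$
u(0,t)-ts/2\ge u(0,t')-(1+\zeta)t'\sigma/2-\Gamma\;.
$$
Put $s'=(1+\eta)(1+\zeta)\sigma$. Choose $t_1$ attaining the supremum in $R_\beta(s')$ to within $1$, and take $t'=\lceil(1+\eta)t_1\rceil$. Given $\beta$, there are at most $M$ possible values of $t_1$. So Lemma \ref{lem:K} shows that, with probability at least $1-\eta$, the right-hand side is at least $R_\beta(s')-\Gamma$.

By concavity and \textbf{R2}, $nH(s)\ge(1-C\eta)nH(s')-C\Lambda$. Thus \eqref{eq:lowerpath} gives
$$
\iota_n\ge(1-C\eta)\,\cI_\beta(n)-\Gamma\;.
$$

\subsection{The upper bound in Theorem \ref{thm:info}}
The function $R_\beta$ is nonincreasing and vanishes beyond $4$. So some $s_0\in\cS$, depending only on $\beta$, satisfies
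$$
R_\beta(s_0)+nH(s_0)\le(1+\eta)\cI_\beta(n)+\Lambda\;.
$$
Let $b=\lceil n/(N-M)\rceil$ and $\Delta=2bH'(s_0)(1+\zeta)/(1-\zeta)$. Start at $(0,N\Delta)$. At odd occurrences of a value of $\sigma(m,t)$, move to $(m,t-\Delta)$. At even occurrences, move to $(m+b,t)$. Stop after $N$ vertical moves. The path ends at a point $(m,0)$ with $n\le m\le Nb\le(1+C\eta)n$.

By \eqref{eq:right} and \eqref{eq:down}, up to an error $\Gamma$, a pair of moves increases $u$ by at most
$$
(1+\zeta)b\,[H(\sigma^\circ)-\sigma^\circ H'(s_0)]\ \le\ (1+\zeta)b\,[H(s_0)-s_0H'(s_0)]\;.
$$
The right-hand side is nonnegative, and there are at most $N$ pairs. An unpaired move increases $u$ by at most $\Gamma$. At the starting point, Lemma \ref{lem:K} gives, with probability at least $1-\eta$,
$$
u(0,N\Delta)\le K_\beta((1+\eta)N\Delta)+\Gamma\le R_\beta(s_0)+(1+\eta)N\Delta s_0/2+\Gamma\;.
$$
The terms in $s_0H'(s_0)$ cancel up to $C\eta\,nH(s_0)$. Using \eqref{eq:mono} to pass from $m$ to $n$, we obtain
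$$
\iota_n\le R_\beta(s_0)+(1+C\eta)nH(s_0)+\Gamma\le(1+C\eta)\,\cI_\beta(n)+\Gamma\;.
$$
Taking $\eta=c\delta$ proves Theorem \ref{thm:info}.\qed

\subsection{Proof of Theorem \ref{thm:error}}
Theorem \ref{thm:info} applies to every sample size up to $2n$, with $2\Lambda$ in place of $\Lambda$. Also $\cI_\beta(2n)\le2\cI_\beta(n)$.

\medskip\noindent\textbf{a) The bound for all estimators.}
Write $d=d(\beta,\bh)$, and suppose that $d<\sigma\le1$. In Case L, $\beta$ lies in the $\sigma$-ball centered at $\bh$. In Case G it lies in one of the two centered at $\pm\sqrt{1-\sigma}\,\bh$. By \eqref{eq:list}, outside a rare event, $\sigma(n,0)\le(1+\eta)d+e^{-\Lambda}$. Then \eqref{eq:right} gives
$$
\iota_{n+b}-\iota_n\le(1+C\eta)bH(d)+\Gamma\;,
$$
and Theorem \ref{thm:info} yields (a).

\medskip\noindent\textbf{b) Construction of an estimator.}
Let $\sigma=\sigma(n-b,0)$. By \eqref{eq:left}, $(1-\zeta)bH(\sigma)\le\iota_{n-b}-\iota_{n-2b}+\Gamma$. In view of Theorem \ref{thm:info}, and after dividing $\delta$ by a constant, it is enough to find an estimator such that, outside a rare event,
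\begin{equation}\label{eq:goal}
bH(d(\beta,\bh))\le(1+C\delta)bH(\sigma)+\Gamma\;,
\end{equation}
for some $\eta$ between $(\delta/\Lambda)^C$ and $\delta$.

Let $\cC_1$ be the union of the sets $\cC(a_0)$ over all centers in all the lists built from $\cD_{n-b,0}$. For a pair $(a,s)$, put
$$
\Xi(a,s)=\sum_{i>n-b}\log\frac{P(Y_i\mid X_i^\top\beta)}{P_{a,s}(Y_i\mid X_i)}\;.
$$
Differences between values of $\Xi$ can be computed from the data. Consider any family of at most $e^\Gamma$ pairs determined by $\cD_{n-b,0}$. By Lemma \ref{lem:dev} and a union bound, outside a rare event, all its members satisfy
\begin{equation}\label{eq:valid}
|\Xi(a,s)-bD_\beta(a,s)|\le\eta\,bD_\beta(a,s)+\Gamma\;.
\end{equation}

In Case G, take $\eta=\delta$, minimize $\Xi$ over $\cC_1$, and let $\bh$ be the axis of the minimizer $(a,s)$. Since $P_{a,s}$ depends on $X$ only through $X^\top\bh$, Gibbs' inequality gives $H(d(\beta,\bh))\le D_\beta(a,s)$. Then \eqref{eq:goal} follows from \eqref{eq:valid} and Lemma \ref{lem:cover}.

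In Case L, Gibbs' inequality only gives $J(\beta-a)\le D_\beta(a,s)$. We must therefore also exclude errors concentrated on a few coordinates. For $j\le\lceil1/\eta\rceil$, let $\cC_{j+1}$ be the union of $\cC_j$ and the sets $\cC(a)$, $(a,s)\in\cC_j$. These families have at most $e^\Gamma$ members.

The numbers $\Xi_j=\min_{\cC_j}\Xi$ are nonincreasing and lie between $-\Gamma$ and $(1+C\eta)bH(\sigma)+\Gamma$. Choose $j$ to minimize $\Xi_j-\Xi_{j+1}$, and let $(\bh,\hat s)$ minimize $\Xi$ over $\cC_j$. Put $w=\beta-\bh$ and $\omega=\eta H(\sigma)+\Gamma/b$. By \eqref{eq:valid},
$$
J(w)\le H(\sigma)+C\omega\qquad\text{and}\qquad J(w)\le\min_{\cC_{j+1}}D_\beta+C\omega\;.
$$
Let $S$ be the set given by Lemma \ref{lem:cover} for $a_0=\bh$. That lemma, \eqref{eq:J} and \textbf{R2} bound the last minimum by $(1+C\eta)J(w_{S^c})+C\Lambda/n$. Hence
$$
0\le J(w)-J(w_{S^c})\le C\omega\;.
$$

Let $k=\lceil\rho(\delta)^{-2}\rceil$ and take $\eta=\delta/k$. Let $\tilde w$ be the concatenation of $w_{S^c}$ and $k$ copies of $w_S$, acting on independent copies of the corresponding predictors. For independent random variables, data processing gives
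$$
h(V_0+V_1+V_2)-h(V_0+V_1)\le h(V_0+V_2)-h(V_0)\;.
$$
So each extra copy of $w_S$ increases $J$ by at most $J(w)-J(w_{S^c})$, and $J(\tilde w)\le H(\sigma)+Ck\omega$.

If $\norm w^2\le ke^{-\Lambda}$, then \eqref{eq:goal} follows from \textbf{R2}. Otherwise $\norm{\tilde w}_\infty\le\rho(\delta)\norm{\tilde w}$. Since $\norm{\tilde w}\ge\norm w$, inequality \eqref{eq:J}, with $\delta$ in place of $\eta$, gives $(1-3\delta)H(\norm w^2)\le J(\tilde w)+2e^{-\Lambda}$. This proves \eqref{eq:goal}.\qed

\section{From the general formula to robust regression}\label{sec:robust}
We now prove Theorem \ref{thm:minimax}. Let $H_f(v)=h(\eps+\sqrt vZ)-h(\eps)$. The bound on $f$ gives $\Prob(|\eps|>x)\le2e^L/x$ and $|h(\eps)|\le CL$.

Let $\beta$ be uniform on the ball of radius $r$, with $r=e^{L^2}$ for (a) and $r=e^{2L^2}$ for (b). It is enough to prove (b) for this prior. Indeed, given any $\beta$ with $\norm\beta\le e^{L^2}$, the statistician can draw $U$ from the prior and add $X_i^\top U$ to each response. The law of $\beta+U$ is within $o(1)$ of the prior in total variation.

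\medskip\noindent\textbf{a) Reduction to Case L.}
Record the responses modulo $e^{10L^2}$, and replace each of them by a uniform variable with probability $e^{-L^2}$. With probability tending to one, no response is altered.

Let $v\le4r^2$. Wrapping changes the entropy of $\eps+\sqrt vZ$ by at most the entropy of the winding number. This number is at least $j\ge1$ in absolute value with probability $O(e^{-7L^2}/j)$, so its entropy is $O(e^{-L^2})$. Mixing with the uniform law changes the entropy by $O(L^2e^{-L^2})$.

After dividing by $r$, we are therefore in Case L, with
$$
H(v/r^2)=H_f(v)+o(1/n)\qquad\text{uniformly for }v\le4r^2\;.
$$
Condition \textbf{R1} holds with $\Lambda=20L^2$. For densities with values in $[e^{-\Lambda},e^\Lambda]$, the divergence $\KL$ is at most $2\Lambda$ times the $L_1$ distance. So the continuity assumption on $f$ and Chebyshev's inequality give \textbf{R2}. They also give $nH_f(e^{-4L})=o(1)$.

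\medskip\noindent\textbf{b) Computation of $R_\beta$.}
Let $\mathcal B$ be the unit ball, and let $\mathsf Z,\mathsf Z'$ be independent standard normal vectors. For the uniform prior on $\mathcal B$,
$$
K_\beta(t)=\log\mathrm{vol}(\mathcal B)+\frac p2\log\frac t{2\pi e}-\E\log\Prob\Big(\beta+\frac{\mathsf Z+\mathsf Z'}{\sqrt t}\in\mathcal B\ \Big|\ \mathsf Z\Big)\;.
$$
The last term, with its sign, is nonnegative. With probability tending to one, $\norm\beta\le1-p^{-2}$. For such $\beta$ and $t\ge p^6$, the conditional probability is at least $1/2$ when $\norm{\mathsf Z}\le p/2$, and always at least $\frac12e^{-\norm{\mathsf Z}^2/2}$. The last term is then $O(1)$.

Since $K_\beta$ is nondecreasing, there is a constant $c_p=O(p)$ such that $R_\beta(s)\ge c_p-\frac p2\log s$ for all $s$, with equality up to $O(1)$ when $s\le p^{-6}$.

\medskip\noindent\textbf{c) Conclusion.}
Let $(1+\delta)p\le m\le2n$. We have $H_f(v)\ge\frac12\log v-CL$. Comparison with $v=e^{-4L}$ shows that $s_f(m)\le e^{CL/\delta}\le r^2p^{-6}$. Consequently,
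$$
\cI_{\beta/r}(m)=c_p+p\log r+\min_{v>0}\Big\{mH_f(v)-\frac p2\log v\Big\}+O(1)=O(pL^2)\;.
$$
Apply Theorem \ref{thm:error} with $L^{-3}$ in place of $\delta$, and with $b=\lfloor\delta n/2\rfloor$. Its error term is $o(p)$ if the exponent $c$ in $L\le p^c$ is small enough. Put $s_-=s_f((1+\delta)n)$ and $s_+=s_f((1-\delta)n)$. Minimizers decrease as $m$ increases, so \eqref{eq:slopes} gives
$$
H_f(\norm{\bh-\beta}^2)\ge H_f(s_-)-o(p/n)\;,\qquad H_f(\norm{\bh-\beta}^2)\le H_f(s_+)+o(p/n)\;,
$$
with probability tending to one. The first bound holds for every estimator and the second for the one we constructed. (Estimators may first be projected onto the ball.)

At the minimizer, $s_-H_f'(s_-)=p/(2(1+\delta)n)$. So concavity gives $H_f(s_-)-H_f((1-\delta)s_-)\ge\delta p/(3n)$. The minimality of $s_+$ gives $H_f((1+\delta)s_+)-H_f(s_+)\ge p\log(1+\delta)/(2n)$. Both parts of the theorem follow.\qed

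\subsection{Sparse signals}
Our second application is the all-or-nothing phenomenon. Reeves, Xu and Zadik \cite{RXZ} proved it for Gaussian errors, large signal-to-noise ratio and $k$ below $\sqrt p$. Luneau, Macris and Barbier \cite{LMB} treated generalized linear models in which $k/p$ tends to zero slowly.

\begin{corollary}
In Case G, let $\pi$ be uniform on the vectors with $k$ entries equal to $k^{-1/2}$ and the others zero, where $1\le k=o(p)$. Let $E=\log\binom pk$. Assume \textbf{R1}--\textbf{R2} with $\Lambda\le E^c$, and let $nH(1)/E\to\alpha\in(0,\infty)$.

If $\alpha>1$, some estimator has $d(\beta,\bh)\to0$ in probability. If $\alpha<1$, every estimator has $H(d(\beta,\bh))/H(1)\to1$ in probability. In particular, $\bh^\top\beta\to0$ in probability if $\alpha<1$ and $H/H(1)$ converges to a strictly increasing function on $[0,1]$.
\end{corollary}
\begin{proof}
By symmetry, $K_\beta(t)=I(\beta;W_t)$. This function is concave and at most $\min(t/2,E)$. Fix $\gamma>0$ and let $t=(2+\gamma)k\log(p/k)$. Thresholding the coordinates of $W_t/\sqrt t$ at $\sqrt{(2+\gamma/2)\log(p/k)}$ makes $o(k)$ errors on average. By Fano's inequality, $K_\beta(t)=(1-o(1))E$.

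Since $E\sim k\log(p/k)$ and $\gamma$ is arbitrary, concavity gives $K_\beta(t)=\min(t/2,E)+o(E)$ uniformly in $t$. Hence $R_\beta(s)=E(1-s)_++o(E)$. As $H$ is concave, $\cI_\beta(m)=\min(E,mH(1))+o(E)$.

Apply Theorem \ref{thm:error} with $b$ a small fixed multiple of $n$, and with $\delta\to0$ slowly. For $\alpha>1$, use also $H(d)\ge dH(1)$.
\end{proof}

\subsection{Other extensions}
The estimators we construct use the prior and the error law, and we make no claim that they can be computed in polynomial time. Theorem \ref{thm:minimax} does not cover error laws with exact atoms, nor discrete predictors. We also leave open the case of predictors with dependent, non-Gaussian entries. The lists and the paths do not depend on the design. Such an extension would need new versions of the three lemmas of Section 3 and of the final selection step in the proof of Theorem \ref{thm:error}.

\appendix
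\section{A local limit theorem}
\begin{lemma}\label{lem:llt}
Let $X$ have independent entries as in Case L, in any dimension. Suppose that $\norm v_\infty,\norm{v'}_\infty\le\rho$, and that the Gram matrix of $v,v'$ is within $\rho$ of the identity, entry by entry. If $T\ge1$ and $\rho T^3\le c$, then the density of $(X^\top v,X^\top v')$ is $1+O(\rho T^3)$ times the standard normal density on $[-T,T]^2$. The complement of this square has probability at most $4e^{-T^2/3}$.
\end{lemma}
\begin{proof}
We use Cram\'er's method of exponential tilting. Let $a_j=(v_j,v_j')$, so that $\norm{a_j}\le2\rho$ and $\sum_ja_ja_j^\top=\mathrm{Id}+O(\rho)$. The vector of interest is $V=\sum_jX(j)a_j$. Integration by parts gives $\E e^{|X(j)|}\le K_0$. For $z\in[-T,T]^2$, a Taylor expansion therefore gives
$$
\log\E e^{z^\top V}=\norm z^2/2+O(\rho T^3)\;.
$$
The tail bound follows from Chernoff's inequality.

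Now tilt the law of $X$ by $e^{z^\top V}$. The entries remain independent, with bounded third moments and densities of bounded total variation. The vector $V$ has mean $z+O(\rho T^2)$ and covariance $\mathrm{Id}+O(\rho T)$.

The characteristic function of a tilted entry has modulus at most $C/|\theta|$, by bounded variation. Its modulus is also at most $1-c\min(\theta^2,1)$, because the density and the variance are bounded. So it is at most $(1+c\theta^2)^{-1/2}$. By concavity of the logarithm, the characteristic function of $V$ at $\theta\in\R^2$ has modulus at most
$$
\prod_j\big(1+c(\theta^\top a_j)^2\big)^{-1/2}\le\big(1+4c\rho^2\norm\theta^2\big)^{-1/(16\rho^2)}\;.
$$
The integral of this bound over $\norm\theta\ge c/\rho$ is $O(\rho)$. For $\norm\theta\le c/\rho$, the third-order expansion shows that the characteristic function is within $C\rho\norm\theta^3e^{-c\norm\theta^2}$ of the normal one with the same mean and covariance.

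By Fourier invers, the tilted density of $V$ at $z$ is $(2\pi)^{-1}(1+O(\rho T^2))$. The original density at $z$ is this quantity multiplied by $e^{-\norm z^2}\E e^{z^\top V}$.
\end{proof}

\end{document}
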